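\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbb H}
\newcommand{\dS}{\mathbb S}
\newcommand{\kk}{\mathsf k}
\newcommand{\cc}{\mathfrak c}
\newcommand{\rr}{\mathfrak r}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SO}{SO}

\title{Volume bounds for hyperplanes in non-arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the totally geodesic hyperplanes of a Gromov--Piatetski-Shapiro hybrid $n$-manifold of volume $V$ have total volume, and hence number, $O(V^{3+4/(n-2)+\eps})$. The bounds of Lindenstrauss--Mohammadi and Ohm--Sanchez had the spectral gap in the exponent. A linear bound is false: some hybrid $3$-manifolds have $\gg V^{4/3}$ hyperplanes. We also give an explicit, triply exponential bound for every closed non-arithmetic hyperbolic manifold. Both upper bounds come from an equidistribution theorem whose exponent depends only on $n$. Its proof combines a Margulis function with decoupling for the cone.
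\end{abstract}

\maketitle

\section{Introduction}

Throughout, a hyperbolic manifold is connected, oriented, complete, of finite volume and of dimension $n\ge3$. A \emph{hyperplane} of $M$ is a complete immersed totally geodesic hypersurface of finite volume. Let $\mathcal N(M)$ be the number of hyperplanes and $\mathcal W(M)$ their total volume. Each has volume $\gg_n1$, so $\mathcal N(M)\ll_n\mathcal W(M)$.

Reid and McMullen asked whether $\mathcal N(M)$ is finite when $M$ is non-arithmetic. Fisher--Lafont--Miller--Stover \cite{FLMS} proved this for the hybrids of Gromov--Piatetski-Shapiro \cite{GPS} and their generalizations (see Section \ref{sec:prelim}). Bader--Fisher--Miller--Stover \cite{BFMS} proved it in general, and Margulis--Mohammadi \cite{MM} did so independently for closed $3$-manifolds. These proofs give no bound. Our first result bounds $\mathcal W(M)$ for hybrids by a fixed power of the volume.

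\begin{thm}\label{thm:hybrid}
For every hybrid $n$-manifold $M$ and every $\eps>0$,
\[
\mathcal N(M)\ll_n\mathcal W(M)\ll_{n,\eps}\vol(M)^{3+\frac4{n-2}+\eps}.
\]
\end{thm}

The closest earlier results are those of Lindenstrauss--Mohammadi \cite{LM} for $n=3$ and Ohm--Sanchez \cite{OS} for all $n$. The bound in \cite{OS} is
\[
\mathcal N(M)\le L\big(\vol(\Sigma)\vol(M)\eta_X^{-1}\kappa_X^{-1}\big)^{L/\kappa}.
\]
Here $\Sigma$ is the gluing hypersurface, $\eta_X$ is an injectivity radius, $\kappa_X$ is the rate of mixing, and $\kappa$ is of order $\kappa_X^2$. The exponent is unbounded over hybrids: $\kappa_X\to0$ when both pieces grow and $\Sigma$ is fixed.

The second result needs no gluing construction. We know of no earlier explicit bound in this generality.

\begin{thm}\label{thm:closed}
Let $M$ be a closed non-arithmetic hyperbolic $n$-manifold, and put $\cc=2+\vol(M)+\sys(M)^{-1}$. Then
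\[
\mathcal W(M)\le\exp\exp\exp(\cc^{\,C}),\qquad C=C(n).
\]
\end{thm}

For $n\ge4$, the inverse of the systole is polynomially bounded in the volume \cite{Rez}, so this bound depends on the volume alone.

Bounds linear in the volume are known for two related counts. Belolipetsky--Bogachev--Kolpakov--Slavich \cite{BBKS} proved one for fc-subspaces. Hu--Zhang \cite{HZ} recently proved one for maximal complex totally geodesic submanifolds of non-arithmetic ball quotients. The analogous statement for hyperplanes is false.

\begin{thm}\label{thm:examples}
For each $n\ge3$ there are cusped hybrid $n$-manifolds $M$ of arbitrarily large volume with
\[
\mathcal N(M)\gg_n\vol(M)^{4/n},\qquad \mathcal W(M)\gg_{n,\eps}\vol(M)^{2+\frac2n-\eps}.
\]
In particular, $\mathcal N(M)/\vol(M)$ is unbounded over non-arithmetic hyperbolic $3$-manifolds.
\end{thm}

So the best exponent for $\mathcal W$ on hybrids lies between $2+\frac2n$ and $3+\frac4{n-2}$. We do not determine it. We also leave open whether $\mathcal N$ is linearly bounded when $n\ge4$, whether Theorem \ref{thm:closed} holds with a polynomial bound, and its extension to cusped manifolds.

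The upper bounds rest on an equidistribution theorem valid for all lattices. Let $G=\SO^\circ(n,1)$, fix $o\in\Hy^n$, and let $\dS=\{v\in\R^{n,1}:\langle v,v\rangle=1\}$. Each $v\in\dS$ is a unit normal of $P_v=v^\perp\cap\Hy^n$. The invariant measure $dv$ on $\dS$ is normalized in \eqref{eq:unfold}.

\begin{thm}\label{thm:equi}
Let $M=\Gamma\backslash\Hy^n$ have volume $V$. Take a nonempty finite family of hyperplanes of $M$, of total volume $W$, and let $Z\subset\dS$ be the set of unit normals of their lifts. Let $\phi$ be smooth and supported in a compact set $\Omega\subset\dS$. If $g\in G$ and the injectivity radius of $M$ at $g^{-1}o$ is at least $\eta\in(0,1]$, then
\[
\Big|\frac VW\sum_{v\in Z}\phi(gv)-\int_{\dS}\phi\,dv\Big|\ll_{n,\Omega,\eps}\eta^{-n}\,\|\phi\|_{C^L}\,V^{\frac32-\frac1n+\eps}\,W^{-\frac12+\frac1n+\eps},\qquad L=L(n).
\]
\end{thm}

This strengthens the effective density theorem \cite[Theorem 1.2]{OS} to equidistribution, and removes the spectral gap from its exponent. For arithmetic lattices, polynomial equidistribution goes back to Einsiedler--Margulis--Venkatesh \cite{EMV}.

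\textbf{Overview of the proofs.}

Step 1: A Margulis function shows that $Z$ has positive dimension down to a power of $V/W$. This idea is taken from \cite{MO,LM,OS}. We use an $L^p$ version in which any positive dimension suffices.

Step 2: We show that the random set $gZ$ is almost invariant under $G$. The projection theorems of \cite{LM,OS} are replaced by Bourgain--Demeter decoupling \cite{BD}, which also underlies the projection theorem of \cite{GGW}. No mixing is used.

Step 3: As in \cite{EMV}, almost invariance gives equidistribution. For us the global geometry enters only through a Poincar\'e constant, as a factor. Theorem \ref{thm:hybrid} then follows from angle rigidity, as in \cite{FLMS,LM,OS}.

Step 4: For Theorem \ref{thm:closed} we take an unbounded Galois conjugate of $\Gamma$, as in \cite{BFMS,MM}. Its boundary map, cut off at a finite time, nearly sends spheres into linear hyperplanes. This is a finitary form of the circle-preserving boundary map of Margulis--Mohammadi \cite{MM}. We deduce that the conjugate is too close to the original representation.

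\section{Preliminaries}\label{sec:prelim}

\textbf{Asymptotic notation.} Implied constants may depend on $n$, $\eps$ and the compact set $\Omega$ at hand, but never on $\Gamma$ or $Z$. We fix the conjugate exponents
\[
p=\frac{2n}{n+2},\qquad q=\frac{2n}{n-2}.
\]

\textbf{Hybrid manifolds.} An \emph{arithmetic block} is a connected $n$-dimensional submanifold of an arithmetic hyperbolic $n$-manifold, with nonempty totally geodesic boundary of finite volume. We call $M$ a \emph{hybrid} if it is built from building blocks in the sense of \cite{FLMS}, and two blocks adjacent along a hypersurface $\Sigma$ are arithmetic blocks from incommensurable manifolds. This includes the manifolds of \cite{GPS}, of Raimbault and of Gelander--Levit. Hybrids are non-arithmetic. We use the following result.

\begin{thm}[Angle rigidity, {\cite[Theorem 4.1]{FLMS}}]\label{thm:angle}
A hyperplane of a hybrid that crosses $\Sigma$ meets it orthogonally.
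\end{thm}

\textbf{Groups and coordinates.} Fix $e\in\dS$ orthogonal to $o$. Let $H\simeq\SO^\circ(n-1,1)$ be its stabilizer, and let $K_H\simeq\SO(n-1)$ be the stabilizer of $o$ in $H$, with probability measure $dk$. On $\rr=e^\perp\simeq\R^n$ choose coordinates with $\langle w,w\rangle=|w_0|^2-2w_+w_-$, such that $K_H$ preserves the Euclidean norm $|w|$. Let $a_\lambda\in H$ act by $(w_+,w_0,w_-)\mapsto(\lambda w_+,w_0,\lambda^{-1}w_-)$.

Orthogonal projection to $\rr$ is an $H$-equivariant chart on $\{v\in\dS:\langle v,e\rangle>0\}$, taking $e$ to $0$. Through it we regard the Euclidean balls $B_r\subset\rr$, $r\le\frac12$, as subsets of $\dS$. Choose $\tau_v\in G$ with $\tau_ve=v$ and $\tau_e=1$, measurable in $v$ and smooth near $B_{1/2}$.

\textbf{Sums over hyperplanes.} Let $Z$, $V$, $W$ be as in Theorem \ref{thm:equi}. The set $Z$ is $\Gamma$-invariant and locally finite, and $V,W\gg1$. Give $X=G/\Gamma$ the Haar measure of mass $V$. The set $Y=\{g\in X:e\in gZ\}$ is a finite union of periodic $H$-orbits, and we give it the Haar measure of mass $W$. For a normalization of $dv$ depending only on $n$, unfolding gives
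\begin{equation}\label{eq:unfold}
\int_X\sum_{v\in gZ}F(v,g)\,dg=\int_{\dS}\int_YF(v,\tau_vy)\,dy\,dv.
\end{equation}
Put $\Theta\phi(g)=\sum_{v\in gZ}\phi(v)$, so that $\int_X\Theta\phi=W\int\phi$. For $b\in G$ write $b\phi=\phi(b^{-1}\cdot)$, and let $D\phi$ be the derived action of $D\in\mathfrak g=\mathrm{Lie}(G)$. Then
\begin{equation}\label{eq:equiv}
\Theta(D\phi)(b^{-1}g)=\Theta\big((\Ad_bD)(b\phi)\big)(g).
\end{equation}
Finally, put $N_\Omega(g)=\#(gZ\cap\Omega)$, $N_r=N_{B_r}$ and $\mathsf N=\|N_{1/2}\|_{L^p(X)}$. Covering $\Omega$ by translates of $B_{1/2}$ shows that $\|N_\Omega\|_p\ll\mathsf N$. Since $N_{1/2}$ is integer valued, $\mathsf N^p\gg W$.

\section{Thick-thin decomposition}

Let $M_\eta$ be the set where the injectivity radius is at least $\eta$. By the Margulis lemma there is $\eta_0=\eta_0(n)$ such that, for $\eta\le\eta_0$, the complement of $M_\eta$ consists of tubes and cusps. As $n\ge3$, the set $M_\eta$ is connected.

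\begin{lem}\label{lem:finite}
$\mathsf N<\infty$.
\end{lem}

\begin{proof}
Represent a cusp by a precisely invariant horoball $\{h>1\}$ in the upper half-space. A hemisphere $P_v$ of large radius meets it in a large ball, which embeds in the corresponding hyperplane of $M$. So the hemispheres $P_v$, $v\in Z$, have bounded radius. By local finiteness, the vertical $P_v$ form finitely many equally spaced parallel families. Thus $N_{1/2}=O_Z(h)$ at height $h$. Finally $\int_1^\infty h^{p-n}dh<\infty$, because $p<2$.
\end{proof}

The next lemma is an $L^p$ form of the eigenvalue bounds of Schoen \cite{Sch} and Dodziuk--Randol \cite{DR}.

\begin{lem}\label{lem:poincare}
Let $u\in W^{1,p}(M)$ have mean $\bar u$. Then $\|u-\bar u\|_p\ll V\|\nabla u\|_p$. If $\eta\le\eta_0$ and $B$ is a ball of radius $\eta/10$ centered in $M_\eta$, then the mean $u_B$ of $u$ over $B$ satisfies $|u_B-\bar u|\ll\eta^{-n}V^{1/q}\|\nabla u\|_p$.
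\end{lem}

\begin{proof}
Two such balls $B,B'$ are joined by a chain of $\ll V\eta^{-n}$ such balls with bounded overlap. The local Poincar\'e inequality and H\"older's inequality give
\[
|u_B-u_{B'}|\ll\eta^{-n}V^{1/q}\|\nabla u\|_p.
\]
Taking $\eta=\eta_0/2$, we get $\|u-u_B\|_{L^p(M_{\eta_0/2})}\ll V\|\nabla u\|_p$.

On a tube or cusp, the unit vector field pointing away from the core or the cusp has divergence at least $n-2\ge1$. Integration by parts gives $\|f\|_p\le p\|\nabla f\|_p$ for $f$ vanishing on $M_{\eta_0}$. Apply this to $u-u_B$ times a Lipschitz cutoff equal to $1$ outside $M_{\eta_0/2}$. We obtain $\|u-u_B\|_p\ll V\|\nabla u\|_p$, and therefore $|\bar u-u_B|\ll V^{1/q}\|\nabla u\|_p$. Both claims follow.
\end{proof}

\section{Sheets and a Margulis function}

\begin{prop}\label{prop:margulis}
For $0<r\le\frac12$ we have $\|N_r\|_p\ll r^{n/p}\big(W^{1/p}+r^{1/(4q)}\mathsf N\big)$.
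\end{prop}

\begin{proof}
We may assume that $r$ is small. Put $\theta=p-1\in(0,1)$, and for $y\in Y$ let
\[
f(y)=\sum_{w\in yZ\cap B_{1/2},\ w\ne0}|w|^{-1/4}.
\]
Then $N_{Cr}(y)\le1+(Cr)^{1/4}f(y)$. By \eqref{eq:unfold},
\[
\int_XN_r^p\ll r^n\int_YN_{Cr}^\theta\ll r^n\Big(W+r^{\theta/4}\int_Yf^\theta\Big).
\]
As $\theta/p=1/q$, it remains to prove that $\int_Yf^\theta\ll\mathsf N^p$.

The coordinate $(kw)_+$ is an affine function on the sphere $S^{n-2}$ with supremum $\asymp|w|$. It is smaller than $\delta|w|$ in absolute value on a set of measure $\ll\delta^{1/2}$. Hence $\int|a_\lambda kw|^{-1/4}dk\ll\lambda^{-1/4}|w|^{-1/4}$. Fix $\lambda=\lambda(n)$ so that the left side is at most $\frac12|w|^{-1/4}$, and let $\mathcal Af(y)=\int f(a_\lambda ky)\,dk$.

The points that $a_\lambda k$ moves into $B_{1/2}$ from outside lie in a fixed compact set $\Omega$, and each contributes $O(1)$. So $\mathcal Af\le\frac12f+CN_\Omega$. By concavity,
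\[
\mathcal A(f^\theta)\le2^{-\theta}f^\theta+CN_\Omega^\theta.
\]
Iterate this and use that $\mathcal A$ preserves the measure on $Y$. For all $T$ and $j$ we get
\[
\int_Y\min(f^\theta,T)\le\int_Y\min(2^{-j\theta}f^\theta,T)+C'\int_YN_\Omega^\theta.
\]
Let $j\to\infty$ and then $T\to\infty$. By \eqref{eq:unfold} again, $\int_YN_\Omega^\theta\ll\int_XN_{1/2}N_{\Omega'}^\theta\ll\mathsf N^p$ for a larger compact set $\Omega'$.
\end{proof}

\section{Decoupling and almost invariance}

This section proves the following estimate.

\begin{prop}\label{prop:almost}
For $0<\eps<1$, $D\in\mathfrak g$ and smooth $\phi$ supported in $\Omega$,
\[
\|\Theta(D\phi)\|_p\ll|D|\,\|\phi\|_{C^{2n}}\,W^{(1-\eps)/p}\,\mathsf N^\eps.
\]
\end{prop}

\subsection{A Euclidean estimate}
We use \cite[Theorem 1.2]{BD} in the following form. Divide the $O(\delta)$-neighborhood of a truncated light cone in $\R^n$ into boundedly overlapping sectors $\theta$ of angular width $O(\delta^{1/2})$. If $\widehat{F_\theta}$ is supported in $\theta$, then
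\begin{equation}\label{eq:dec}
\Big\|\sum_\theta F_\theta\Big\|_q\ll\delta^{-\eps}\Big(\sum_\theta\|F_\theta\|_q^2\Big)^{1/2}.
\end{equation}
Let $\chi$ be a smooth radial function on $\rr$, equal to $1$ on $B_1$ and supported in $B_2$. Let $S_T$ be the Fourier multiplier $\chi(\xi/T)$. The letters $\mu,\nu$ range over $1,2,4,\dots$.

\begin{lem}\label{lem:flat}
For a compactly supported distribution $u$ on $\rr$, $\lambda\ge2$ and $T>0$,
\[
\Big(\int_{K_H}\|S_T(u\circ ka_\lambda)\|_p^p\,dk\Big)^{1/p}\ll\sum_{\mu\le8\lambda}\mu^{1-\frac n2+\eps}\|S_{\mu T}u\|_p.
\]
\end{lem}

\begin{proof}
By scaling, take $T=1$. We have $S_1(u\circ ka_\lambda)=(A_ku)\circ ka_\lambda$, where $A_k$ is the multiplier $\chi(a_\lambda k^{-1}\xi)$. The kernels of the $A_k$ are bounded in $L^1$, and the multipliers vanish for $|\xi|>2\lambda$. Put $\Pi_1=S_1$ and $\Pi_\mu=S_\mu-S_{\mu/2}$. Then $A_k=\sum_{\mu\le4\lambda}A_k\Pi_\mu S_{2\mu}$. By duality it suffices to show that
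\begin{equation}\label{eq:dual}
\Big\|\int A_k\Pi_\mu F_k\,dk\Big\|_q\ll\mu^{1-\frac n2+\eps}\Big(\int\|F_k\|_q^q\,dk\Big)^{1/q}.
\end{equation}
This is trivial for bounded $\mu$, so let $\mu$ be large.

On the Fourier support of $A_k\Pi_\mu$, the vector $k^{-1}\xi=(\xi_+,\xi_0,\xi_-)$ satisfies $|\xi_+|\le2/\lambda$, $|\xi_0|\le2$ and $|\xi_-|\asymp\mu\ll\lambda$. So $\langle\xi,\xi\rangle=O(1)$. After dividing by $\mu$, the support lies within $O(\mu^{-2})$ of the cone, in a pair of opposite sectors of angular width $O(\mu^{-1})$ determined by $k$.

Partition $K_H$ into sets $K_\theta$ of measure $\asymp\mu^{2-n}$ according to the sector. By Cauchy--Schwarz,
\[
\Big\|\int_{K_\theta}A_k\Pi_\mu F_k\,dk\Big\|_q^2\ll\mu^{2-n}\int_{K_\theta}\|F_k\|_q^2\,dk.
\]
Apply \eqref{eq:dec} with $\delta=\mu^{-2}$ to each half of the cone. Since $q\ge2$, this gives \eqref{eq:dual}.
\end{proof}

Let $\mathcal B_r$ be the set of smooth $\phi$ supported in $B_r$ with $|\partial^\alpha\phi|\le r^{-n-|\alpha|}$ for $|\alpha|\le2n$. Put $\mathcal M_ru(z)=\sup_{\phi\in\mathcal B_r}|u(\phi(\cdot-z))|$. Then
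\begin{equation}\label{eq:max}
\|S_{1/r}u\|_p\ll\|\mathcal M_{r/2}u\|_p,\qquad\|\mathcal M_{2r}u\|_p\ll\sum_\nu\nu^{-2n}\|S_{\nu/r}u\|_p.
\end{equation}
For the first inequality, write the kernel of $S_{1/r}$ as a rapidly convergent combination of translates of elements of $\mathcal B_{r/2}$. For the second, split $u$ into dyadic frequency pieces. Write the piece of frequency $\nu/r$, $\nu\ge2$, as $\Delta^n$ of a function whose $L^p$ norm is smaller by a factor $O((r/\nu)^{2n})$, and move $\Delta^n$ onto $\phi$.

\subsection{Passing to smaller scales}
Define
\[
E(r)=\Big\|\sup\big\{|\Theta(D\phi)|:\phi\in\mathcal B_r,\ |D|\le1\big\}\Big\|_{L^p(X)}.
\]

\begin{lem}\label{lem:rec}
For each $\lambda\ge2$ there is $r_0=r_0(n,\lambda)>0$ such that, for $r\le r_0$,
\[
E(r)\ll\lambda^{-1}\sum_\nu\sum_{\mu\le8\lambda}\nu^{-2n}\mu^{1-\frac n2+\eps}E\Big(\frac r{\mu\nu}\Big).
\]
The implied constant does not depend on $\lambda$.
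\end{lem}

\begin{proof}
Let $(D_i)$ be a basis of $\mathfrak g$. Let $\zeta$ be a cutoff at scale $\lambda r$, equal to $1$ on $B_{4\lambda r}$ and supported in $B_{8\lambda r}$. For $g\in X$ define distributions on $\rr$ by $u_g^i(\phi)=\Theta(D_i(\zeta\phi))(g)$.

Let $s\le r$ and $\phi\in\mathcal B_{s/2}$. The function $\zeta\,\phi(\cdot-z)$ vanishes unless $|z|\le9\lambda r$, and in that case it lies in $\tau_z(C\mathcal B_s)$. By \eqref{eq:equiv}, \eqref{eq:max} and the invariance of Haar measure,
\begin{equation}\label{eq:upper}
\int_X\|S_{1/s}u_g^i\|_p^p\,dg\ll(\lambda r)^nE(s)^p.
\end{equation}

Let $\mathfrak n=\{D:\Ad(a_\lambda)D=\lambda^{-1}D\}$. The span of $\Ad(K_H)\mathfrak n$ is $H$-invariant, and it meets both irreducible summands of $\mathfrak g\simeq\mathrm{Lie}(H)\oplus\rr$. So it is all of $\mathfrak g$. Up to a constant, we may therefore restrict the supremum defining $E(r)$ to $D\in\mathfrak n$.

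Take such a $D$, and let $\phi\in\mathcal B_r$, $|z|\le\lambda r$, $k\in K_H$ and $b=\tau_zka_\lambda$. Then $|\Ad_bD|\ll\lambda^{-1}$. The map
\[
w\mapsto b^{-1}(z+ka_\lambda w)
\]
fixes $0$, and for fixed $\lambda$ it tends smoothly to the identity near $0$ as $z\to0$. So if $r\le r_0$, the function $w\mapsto(b\phi)(z+ka_\lambda w)$ lies in $C\mathcal B_{2r}$, with $C=C(n)$. In particular $\zeta=1$ on the support of $b\phi$. By \eqref{eq:equiv},
\[
|\Theta(D\phi)(b^{-1}g)|\ll\lambda^{-1}\sum_i\mathcal M_{2r}(u_g^i\circ ka_\lambda)\big((ka_\lambda)^{-1}z\big).
\]
Take the supremum over $D$ and $\phi$, and integrate the $p$-th power over $g$, $k$ and $z$:
\[
(\lambda r)^nE(r)^p\ll\lambda^{-p}\sum_i\int_X\int_{K_H}\|\mathcal M_{2r}(u_g^i\circ ka_\lambda)\|_p^p\,dk\,dg.
\]
Now apply \eqref{eq:max}, Lemma \ref{lem:flat} and \eqref{eq:upper}, in that order.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:almost}]
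Put $E^*(r)=\sup_{s\le r}s^{n/2}E(s)$. We have $E(s)\ll s^{-n-1}\|N_s\|_p$ and $n/p=n/2+1$. So Proposition \ref{prop:margulis} and Lemma \ref{lem:finite} give
\begin{equation}\label{eq:apriori}
E^*(r)\ll W^{1/p}+r^{1/(4q)}\mathsf N<\infty.
\end{equation}
Apply Lemma \ref{lem:rec} with a small $\eps'$ in place of $\eps$, and split the sum at $\mu=\lambda^{1/2}$. For $r\le r_0$ this gives
\[
E^*(r)\ll\lambda^{(\eps'-1)/2}E^*(r)+\lambda^{\eps'}E^*(r\lambda^{-1/2}).
\]
Fix $\lambda=\lambda(n,\eps')$ large. The first term is then absorbed, and $E^*(r)\le\lambda^{2\eps'}E^*(r\lambda^{-1/2})$. Iterating and using \eqref{eq:apriori}, we find for all $r\le1$ that
\[
E(r_0)\ll r^{-4\eps'}\big(W^{1/p}+r^{1/(4q)}\mathsf N\big).
\]
Choose $r$ with $r^{1/(4q)}\asymp W^{1/p}/\mathsf N$, and take $\eps'=\eps/(16q)$. Then $E(r_0)\ll W^{(1-\eps)/p}\mathsf N^\eps$. A partition of unity on $\Omega$ and \eqref{eq:equiv} finish the proof.
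\end{proof}

\section{Galois conjugates}\label{sec:galois}

In this section $M$ is closed and non-arithmetic, and $\cc$ is as in Theorem \ref{thm:closed}. The letter $R$ denotes a number in $[2,\exp\exp(\cc^C)]$, where $C=C(n)$ may increase from one occurrence to the next. Thus $R^{\cc}$ and $R^{\log R}$ may again be written $R$.

The nerve of a cover by small balls shows that $\diam M\le\cc^C$, and that $\Gamma$ has a presentation with at most $\cc^C$ generators and relators of length at most $3$. We take the generating set symmetric. Generators move $o$ by at most $\cc^C$, and word length satisfies $|\gamma|\le\cc^C(1+d(o,\gamma o))$.

We use the Euclidean norm on $\C^{n+1}$. On $\kk^{n+1}$, for $\kk$ a finite extension of $\mathbb Q_\ell$, we use the maximum norm for the absolute value extending that of $\mathbb Q_\ell$.

\begin{lem}\label{lem:arith}
There are a real number field $F$ of degree at most $R$, a conjugate $\gamma\mapsto\gamma^\flat$ of $\Gamma$ with entries in $F$, and an embedding $\sigma$ of $F$ in $\kk=\C$ or in a non-archimedean completion $\kk$ of $F$, such that $\rho(\gamma)=\sigma(\gamma^\flat)$ has the following properties.
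\begin{enumerate}
\item[(a)] Let $s\ge1$ and $d(o,\gamma o)\le s$. Then $\|\rho(\gamma)\|\le R^s$. A nonzero determinant of size $(n+1)^2$ formed from entries of such matrices has absolute value at least $R^{-s}$.
\item[(b)] For each $B\ge2$ there is $\gamma$ with $|\gamma|\le RB^4$ and $\|\rho(\gamma)\|>B$.
\item[(c)] If $\kk=\C$, there is $\gamma_0$ with $d(o,\gamma_0o)\le\cc^C$ and $|\tr\wedge^2\rho(\gamma_0)-\tr\wedge^2\gamma_0|\ge1/R$.
\end{enumerate}
\end{lem}

\begin{proof}
The first step resembles an argument of Scull \cite{Scu}. The variety $\mathrm{Hom}(\Gamma,\mathrm O(n,1))$ is defined by $\cc^C$ quadratic equations with bounded integer coefficients in $\cc^C$ variables. The $G$-conjugacy class of the inclusion is open in it by Weil's local rigidity, and closed by irreducibility. So it is a connected component. Every component of such a variety contains a point whose coordinates generate a field of degree at most $\exp(\cc^C)$ and have logarithmic height at most $\exp(\cc^C)$ \cite[Chapter 13]{BPR}. This gives $F$ and $\gamma^\flat$. Liouville's inequality gives (a) at every place.

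If $\Gamma$ were bounded at every place of its adjoint trace field other than the inclusion, it would be arithmetic; see \cite[\S3]{BFMS}. Choose another place where it is unbounded, and extend it to $\sigma$. By Borel density, $\rho(\Gamma)$ spans the matrix algebra.

(c) The adjoint representation is $\wedge^2$. The algebra generated by the pairs $(\wedge^2\rho(\gamma),\wedge^2\gamma)$ is spanned by words of length $O(1)$. The difference of the two traces is a linear form that does not vanish on this algebra. So it is nonzero on such a word, and Liouville's inequality applies.

(b) Suppose first that $\kk$ is non-archimedean, with valuation ring $\mathcal O$. Let $\mathcal A_j$ be the $\mathcal O$-span of the images of words of length at most $j$. For $j=(n+1)^2$ it has a basis of determinant at least $1/R$ in absolute value. The chain $\mathcal A_j$ never stabilizes, because $\rho$ is unbounded. So this determinant grows by a factor at least $2^{1/R}$ at each step, which proves (b).

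Now let $\kk=\C$, and suppose that $\|\rho(\gamma)\|\le B$ whenever $|\gamma|\le J$. Let $T(Q)$ be the mean of $\rho(s)^*Q\rho(s)$ over the generators $s$. The matrix $Q=J^{-1}\sum_{j<J}T^j(I)$ satisfies $Q\ge B^{-2}I$ and $\|T(Q)-Q\|\le2B^2/J$. By Liouville's inequality the nonzero singular values of $T-1$ are at least $1/R$. So $T$ fixes a Hermitian matrix $Q'$ within $RB^2/J$ of $Q$, and $Q'$ is positive definite if $J>RB^4$. In an orthonormal basis for $Q'$, the mean of $\tr\rho(s)^*\rho(s)$ is $n+1$. As $\det\rho(s)=1$, the inequality of arithmetic and geometric means forces each $\rho(s)$ to be unitary. This contradicts unboundedness.
\end{proof}

The next lemma uses the Bourgain--Gamburd device of turning approximate linear relations into exact ones.

\begin{lem}\label{lem:nc}
There is $c=c(n)>0$ with the following property. Let $w\in\kk^{n+1}$ be a unit vector, $\varphi$ a unit covector and $s\ge1$. Then at most $Re^{(n-1-c)s}$ elements $\gamma$ satisfy $d(o,\gamma o)\le s$ and $|\varphi(\rho(\gamma)^{-1}w)|\le R^{-s}$.
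\end{lem}

\begin{proof}
By Cramer's rule and Lemma \ref{lem:arith}(a), the images of these elements do not span the matrix algebra. Hence neither do the real matrices $\gamma$, and some real linear form $l$ of norm one vanishes on them.

Consider those with $d=d(o,\gamma o)\in(j-1,j]$. The Cartan decomposition gives $\gamma=e^d\,\xi\otimes\xi'+O(1)$. Here $\xi,\xi'\in S^{n-1}$ are the directions of $\gamma o$ and $\gamma^{-1}o$, viewed as a normalized null vector and covector. Such tensors span all matrices. So the polynomial $l(\xi\otimes\xi')$ has supremum $\gg1$, and by the Remez inequality it is at most $\delta$ in absolute value on a set of measure $\ll\delta^{2c}$.

Write $\gamma=\gamma_1\gamma_2$, with $\gamma_1o$ within $\diam M$ of the midpoint of $[o,\gamma o]$. Then $\gamma_2^{-1}o$ is within $\diam M$ of the midpoint of $[o,\gamma^{-1}o]$. Balls of radius $1/R$ about the points $(\gamma_1o,\gamma_2^{-1}o)\in\Hy^n\times\Hy^n$ are disjoint. They consist of pairs of points within $j/2+\log R$ of $o$ whose directions satisfy $|l|\le Re^{-j/2}$. The set of such pairs has volume at most $Re^{(n-1-c)j}$. Sum over $j$.
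\end{proof}

Fix a Dirichlet domain $\mathcal F$ about $o$, with boundary points assigned so that each $x\in\Hy^n$ lies in $[x]\mathcal F$ for a unique $[x]\in\Gamma$. Let $x_t(\xi)$ be the point at distance $t$ from $o$ toward $\xi\in S^{n-1}$, and put $\gamma_t(\xi)=[x_t(\xi)]$. The following is an effective form of Furstenberg's positivity theorem, proved by the spectral method of Guivarc'h.

\begin{lem}\label{lem:growth}
We have $\|\rho(\gamma_t(\xi))^{-1}\|\ge e^{t/R}$ outside a set of $\xi$ of measure at most $Re^{-t/R}$.
\end{lem}

\begin{proof}
Let $\pi$ be the unitary representation of $\Gamma$ on $L^2(\kk^{n+1})$. Suppose that every generator moves a unit vector $f$ by at most $\epsilon$. We claim that $\epsilon\ge1/R$.

The probability measure $m=|f|^2dw$ is moved by $\gamma$ by at most $2\epsilon|\gamma|$ in total variation. For a unit covector $\varphi$, put $U_\varphi=\{w:|\varphi(w)|\le\delta\|w\|\}$. The ball of radius $s$ contains at least $e^{(n-1)s}/R$ points of $\Gamma o$. By Lemma \ref{lem:nc}, we can choose $s\le\log R$ and $\delta=1/R$ so that, for each $w\neq0$, at most a tenth of the corresponding $\gamma$ have $\rho(\gamma)^{-1}w\in U_\varphi$. Averaging over them gives $m(U_\varphi)\le\frac1{10}+R\epsilon$ for every $\varphi$.

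By Lemma \ref{lem:arith}(b) there is $\gamma$ with $|\gamma|\le R$ and $\|\rho(\gamma)\|>\delta^{-2}$. Its largest and smallest singular directions give unit covectors with
\[
|\varphi(w)|\,\|\rho(\gamma)\|\le\|\rho(\gamma)w\|,\qquad|\varphi'(\rho(\gamma)w)|\le\|w\|.
\]
So $\rho(\gamma)$ maps the complement of $U_\varphi$ into $U_{\varphi'}$. Hence $\frac9{10}\le\frac1{10}+R\epsilon$, which proves the claim.

Apply the Poincar\'e inequality on the ball of radius $\cc^C$ about $o$ to $\pi$-equivariant functions on $\Hy^n$. With the claim, it shows that the Laplacian on such functions has spectrum in $[1/R,\infty)$. Averaging over spheres of radius $t$ is the spherical function of this Laplacian, so it has norm at most $Re^{-t/R}$.

Test this on $x\mapsto\pi([x])1_{\mathsf B}$, where $\mathsf B$ is the unit ball of $\kk^{n+1}$. We have $|\mathsf B\cap\rho(\gamma)\mathsf B|\ge\|\rho(\gamma)^{-1}\|^{-R}|\mathsf B|$. By Markov's inequality, $\|\rho([y])^{-1}\|\ge e^{t/R}$ for all pairs $x\in\mathcal F$, $d(x,y)=t$, outside a proportion $Re^{-t/R}$. Restrict to $x$ within $1/R$ of $o$. The point $y$ in direction $\xi$ is then within $O(1)$ of $x_t(\xi)$, and the lemma follows from Lemma \ref{lem:arith}(a).
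\end{proof}

\section{Approximate collineations}\label{sec:coll}

In this section all objects depend on a parameter $t\to\infty$, including the local field $\kk$. Call a quantity
\begin{itemize}
\item \emph{tiny} if its norm is at most $\exp(-t^{1-o(1)})$,
\item \emph{moderate} if its norm is at most $\exp(t^{1/2+o(1)})$,
\item \emph{sizeable} if the reciprocal of its norm is moderate.
\end{itemize}
We write $x\approx y$ if $x-y$ is tiny. A property holds for \emph{most} points if it fails on a set of measure at most $t^{-c}$, for some $c=c(n)>0$. All these bounds are uniform in any auxiliary variables. A tiny quantity times a moderate one is tiny.

Fubini's theorem applies to ``most'', at the cost of decreasing $c$. Call a map \emph{dominant} if it is analytic near a compact domain, depends only on $n$, and is a submersion almost everywhere. The set where such a map has Jacobian less than $\delta$ has measure $\ll\delta^{c'}$. So a property of most points pulls back under a dominant map to a property of most points. We use these two facts a bounded number of times.

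\begin{lem}\label{lem:additive}
Fix $r=r(n)>0$. Let $f$ and $h$ be measurable $\kk$-valued functions on $\R$. Suppose that $f$ is moderate at most points of $[-2r,2r]$, and that $f(x+s)-f(x)\approx h(s)$ for most $(x,s)\in[-r,r]^2$. Then $f(x)\approx\alpha x+\beta$ for most $|x|\le r/20$, with $\alpha$ and $\beta$ moderate. If $\kk$ is non-archimedean, the term $\alpha x$ is absent.
\end{lem}

\begin{proof}
We combine classical arguments of de Bruijn and Hyers. Fix any $|s|\le r/4$. For most $(x,y)\in[-r/2,r/2]^2$ we have $f(x+s)-f(x)\approx h(s-y)+h(y)$. Fixing $y$, we obtain $\tilde h(s)$ such that $f(x+s)-f(x)\approx\tilde h(s)$ for most $|x|\le r/2$. Hence $\tilde h$ is moderate everywhere, and $\tilde h(s+s')\approx\tilde h(s)+\tilde h(s')$ for \emph{all} $|s|,|s'|\le r/8$.

If $\kk=\C$, subtract a linear function so that $\tilde h(r/8)=0$. For $0\le s\le r/8$ we then have $2\tilde h(s)\approx\tilde h(s')$, where $s'\in[0,r/8]$ is congruent to $2s$ modulo $r/8$. If $\kk$ has residue characteristic $\ell$, the ultrametric inequality gives $\tilde h(s)\approx\ell\,\tilde h(s/\ell)$. In either case, $\sup_{[0,r/8]}|\tilde h|$ is at most half of itself plus a tiny error, so it is tiny. Negative $s$ are covered by additivity. Finally, use Fubini's theorem to fix $x$ near $0$.
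\end{proof}

Let $\Omega_0\subset\dS$ be a sufficiently large compact ball about $e$, depending only on $n$. Call $(v,\xi)$ \emph{incident} if $\xi\in\partial P_v$. We measure incident pairs by $dv$ and the round probability measure on $\partial P_v$.

\begin{prop}\label{prop:coll}
Let $\psi$ be a measurable map from $S^{n-1}$ to unit covectors on $\kk^{n+1}$, and let $\Phi$ be a measurable map from $\Omega_0$ to unit vectors. Assume the following.
\begin{enumerate}
\item[(P1)] $\psi(\xi)\Phi(v)$ is tiny for most incident pairs.
\item[(P2)] For each unit vector $w$, $\psi(\xi)w$ is sizeable for most $\xi$.
\end{enumerate}
Then $\kk=\C$ for large $t$. Moreover, there is a matrix $A$, with $A$ and $A^{-1}$ moderate, such that $\Phi(v)\wedge Av$ is tiny for most $v$ in a neighborhood $U$ of $e$ that depends only on $n$.
\end{prop}

\begin{proof}
\emph{General position.} Fix a unit covector $\varphi$. Repeated use of (P2) shows that $\varphi\wedge\psi(\xi_1)\wedge\dots\wedge\psi(\xi_n)$ is sizeable for most $(\xi_i)$. On tuples $(v,\xi_1,\dots,\xi_n)$ with all $\xi_i\in\partial P_v$, the map forgetting $v$ is dominant. So by (P1), $\varphi(\Phi(v))$ is sizeable for most $v$. Repeated use of this gives:
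\begin{equation}\label{eq:gp}
\Phi(v_0)\wedge\dots\wedge\Phi(v_n)\text{ is sizeable for most }(v_0,\dots,v_n).
\end{equation}

\emph{Collinearity.} Let $v_1,v_2,v_3$ lie in a positive definite $2$-plane, which ranges over a fixed compact family with nonempty interior. Choose $\xi_1,\dots,\xi_{n-1}$ on the sphere $S^{n-3}$ at infinity orthogonal to that plane; for $n=3$ take its two points. The maps from such configurations to $(\xi_1,\dots,\xi_{n-1})$ and to each $(v_i,\xi_j)$ are dominant. So for most configurations, the three $\Phi(v_i)$ are annihilated up to tiny errors by $n-1$ covectors whose wedge is sizeable. Hence:
\begin{equation}\label{eq:col}
\Phi(v_1)\wedge\Phi(v_2)\wedge\Phi(v_3)\text{ is tiny for most such triples.}
\end{equation}

\emph{Coordinates.} Extend $\Phi$ to be constant on rays. Take $b_0=e$, a spacelike $b_1\perp e$, and a basis $b_2,\dots,b_n$ of $\{e,b_1\}^\perp$ made of spacelike vectors. This is possible because $n\ge3$. Put $v(x)=b_0+\sum x_ib_i$, for $x$ in a small fixed cube about $0$. The planes spanned by $\{v(x),b_j\}$, by $\{b_1,b_i\}$ and by $\{v(x),b_1+b_i\}$, $i\ge2$, are positive definite. They remain so when the basis is slightly perturbed.

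The group $\mathrm{GL}_{n+1}(\R)$ is transitive on bases and on collinear triples of distinct projective points. So each configuration used below depends dominantly on the basis and the other parameters. By Fubini's theorem we can fix a perturbed basis for which \eqref{eq:gp} and \eqref{eq:col} apply for most values of the other parameters.

Write $\Phi_i=\Phi(b_i)$. By \eqref{eq:gp}, for most $x$ the vector $\Phi(v(x))$ is proportional to
\[
w(x)=\Phi_0+\sum_{i\ge1}f_i(x)\Phi_i,\qquad f_i(x)\text{ moderate}.
\]
Let $x'$ differ from $x$ only in coordinate $j$. Applying \eqref{eq:col} to $v(x),v(x'),b_j$ gives $f_i(x')\approx f_i(x)$ for $i\ne j$, for most such pairs. Changing one coordinate at a time, we may assume that $f_i$ is a function of $x_i$ alone, with $w(x)$ correct up to a tiny error for most $x$.

By \eqref{eq:col} and \eqref{eq:gp}, $\Phi(b_1+b_i)\approx\alpha_i\Phi_1+\beta_i\Phi_i$ with $\alpha_i,\beta_i$ moderate and sizeable. Apply \eqref{eq:col} to $v(x)$, $v(x)+s(b_1+b_i)$ and $b_1+b_i$, and take the coefficient of $\Phi_0\wedge\Phi_1\wedge\Phi_i$. For most $(x_1,x_i,s)$ we get
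\[
\beta_i\big(f_1(x_1+s)-f_1(x_1)\big)\approx\alpha_i\big(f_i(x_i+s)-f_i(x_i)\big).
\]
Fixing $x_1$ or $x_i$ shows that Lemma \ref{lem:additive} applies to each of $f_1,\dots,f_n$.

If $\kk$ is non-archimedean, $w(x)$ is constant up to a tiny error for most small $x$, contradicting \eqref{eq:gp}. So $\kk=\C$, and $w(x)\approx Av(x)$ for a moderate matrix $A$. By \eqref{eq:gp}, $\det A$ is sizeable.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:equi}]
We may assume that $\eta\le\eta_0$ and $\eps\le\frac12$. Put $\mathcal E=W^{(1-\eps)/p}\mathsf N^\eps$. Fix a smooth compactly supported $\phi_0\ge0$ of integral one that depends only on $\langle v,o\rangle$ and is positive on the closure of $B_{1/2}$. Then $u=\Theta\phi_0$ is a function on $M$ with mean $W/V$, and $\|\nabla u\|_p\ll\mathcal E$ by Proposition \ref{prop:almost}. Lemma \ref{lem:poincare} gives
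\[
\mathsf N\ll\|u\|_p\ll W+V\mathcal E.
\]
Since $\mathsf N$ is finite, it follows that $\mathsf N\ll(VW)^2$. Hence $\mathcal E\ll W^{1/p}(VW)^{2\eps}$.

Derivatives of $\Theta(D\phi)$ are functions of the same form. A unit ball about $g$ in $G$ maps to $X$ with multiplicity $\ll\eta^{-n}$. So Proposition \ref{prop:almost} and Sobolev embedding give
\begin{equation}\label{eq:pointwise}
|\Theta(D\phi)|\ll\eta^{-n}|D|\,\|\phi\|_{C^L}\,\mathcal E\qquad\text{near }g.
\end{equation}
With Lemma \ref{lem:poincare}, this yields $|u(g)-W/V|\ll\eta^{-n}V^{1/q}\mathcal E$.

The function $\phi-(\int\phi)\phi_0$ has integral zero and $\dS$ is connected. So it is the divergence of a compactly supported vector field. That is, it equals $\sum D_i\phi_i$ with $\|\phi_i\|_{C^L}\ll\|\phi\|_{C^L}$ and supports in a fixed compact set. By \eqref{eq:pointwise},
\[
\Big|\Theta\phi(g)-\frac WV\int\phi\Big|\ll\eta^{-n}\|\phi\|_{C^L}V^{1/q}W^{1/p}(VW)^{2\eps}.
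\]
Multiply by $V/W$ and note that $1/q=\frac12-\frac1n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hybrid}]
Take any nonempty finite family of hyperplanes, of total volume $W$. The group $\pi_1(\Sigma)$ is non-elementary, so $\Sigma$ meets $M_{\eta_0}$. Choose $g$ so that $g^{-1}P_e$ is a lift of $\Sigma$ and $g^{-1}o$ lies over $M_{\eta_0}$. By Theorem \ref{thm:angle}, $gZ$ misses the open set $\{0<\langle v,e\rangle<1\}$. Apply Theorem \ref{thm:equi} to a fixed $\phi$ of integral one supported there. We obtain
\[
1\ll V^{\frac32-\frac1n+\eps}W^{-\frac12+\frac1n+\eps}.
\]
After renaming $\eps$, this is $W\ll V^{(3n-2)/(n-2)+\eps}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Suppose that no constant $C$ works. Then there is a sequence of manifolds and finite families of hyperplanes such that $t=(\log W)/C_1$ tends to infinity and every quantity $R$ of Section \ref{sec:galois} is $t^{o(1)}$. Here $C_1=C_1(n)$ is a large constant. We use the language of Section \ref{sec:coll}.

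Take $\rho$ and $\gamma_0$ from Lemma \ref{lem:arith}, with $\gamma_0=1$ if $\kk\neq\C$. Choose $g_0=1,g_1,\dots,g_J=\gamma_0$ in $G$, with $J\le\cc^C$, so that all the sets $U\cap g_j^{-1}g_{j+1}U$ contain a fixed open set. Let $\Omega$ be a set $\{|\langle v,o\rangle|\le R\}$ containing all $g_j\Omega_0$. The $g_j$ distort the measures involved by at most $R$.

\emph{The map $\psi$.} Put $s=\sqrt t$ and write $\gamma_t(\xi)=\gamma_s(\xi)\gamma'$. Let $\varphi_{\gamma'}$ be a unit covector with $|\varphi_{\gamma'}(w)|\,\|\rho(\gamma')^{-1}\|\le\|\rho(\gamma')^{-1}w\|$ for all $w$. Let $\psi(\xi)$ be $\varphi_{\gamma'}\circ\rho(\gamma_s(\xi))^{-1}$, normalized. By Lemma \ref{lem:growth}, for most $\xi$ and all $w$,
\begin{equation}\label{eq:psi}
|\psi(\xi)w|\le R^se^{-t/R}\,\|\rho(\gamma_t(\xi))^{-1}w\|.
\end{equation}
Now fix a unit vector $w$. There are at most $Re^{(n-1)(t-s)}$ possible $\gamma'$. For each, Lemma \ref{lem:nc} leaves at most $Re^{(n-1-c)s}$ values of $\gamma_s$ for which $|\psi(\xi)w|\le R^{-s}$. Each pair $(\gamma_s,\gamma')$ occurs for a set of $\xi$ of measure at most $Re^{-(n-1)t}$. So the exceptional $\xi$ have measure at most $Re^{-cs}$, and (P2) holds.

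\emph{Slow growth along hyperplanes.} Let $v\in Z$. By Borel density, $\R v$ is the fixed space of the stabilizer $\Gamma_v$. So the fixed space of $\Gamma_v^\flat$ is an $F$-rational line. Applying $\sigma$, we can choose nonzero vectors $\hat v\in\kk^{n+1}$ with $\widehat{\gamma v}=\rho(\gamma)\hat v$. The function $x\mapsto\log\|\rho([x])^{-1}\hat v\|$ descends to the closed manifold $S=\Gamma_v\backslash P_v$. Averaging over unit balls changes it by at most $R$ and gives a function $u$ with $|\nabla u|\le R$.

Geodesic segments of length $t$ in $S$ satisfy a Markov type inequality:
\[
\int_{T^1S}|u(x_t)-u(x_0)|^2\le2t\int_S|\nabla u|^2,
\]
where the fibers of $T^1S$ have mass one. To see this, expand $u$ in eigenfunctions. The spherical function $\omega$ of eigenvalue $\lambda$ satisfies $(\omega'\sinh^{n-2})'=-\lambda\omega\sinh^{n-2}$ and $|\omega|\le1$. Hence $|\omega'|\le\lambda$ and $1-\omega(t)\le\lambda t$, which is the inequality.

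For $v\in Z\cap\Omega$ put
\[
I(v)=\int_{\partial P_v}\Big|\log\frac{\|\rho(\gamma_t(\xi))^{-1}\hat v\|}{\|\hat v\|}\Big|^2d\xi.
\]
Start the geodesics at points of $P_v$ within $\log R$ of $o$. Their endpoints are then within $\log R$ of the points $x_t(\xi)$. Each point of each $S$ is used at most $R$ times as $v$ varies. Therefore $\sum_{v\in Z\cap\Omega}I(v)\le RtW$.

\emph{The map $\Phi$.} If $C_1$ is large, Theorem \ref{thm:equi} shows that every ball of radius $e^{-t}$ in $\Omega$ contains at least $e^{-nt}W/R$ points of $Z$. For $v\in\Omega$, choose $v'\in Z$ within $e^{-t}$ of $v$ with $I(v')$ minimal, and let $\Phi(v)$ be $\hat v'$, normalized. The minimum is at most the mean, so $\int_\Omega I(v')\,dv\le Rt$. (We apply the preceding bounds on a slightly larger $\Omega$.)

The sphere $\partial P_v$ is carried to $\partial P_{v'}$ by a similarity that moves points by at most $Re^{-t}$. This moves $x_t(\xi)$ by at most $R$. By Chebyshev's inequality, most incident pairs satisfy
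\begin{equation}\label{eq:slow}
\|\rho(\gamma_t(\xi))^{-1}\Phi(v)\|\le\exp(t^{2/3}).
\end{equation}
With \eqref{eq:psi}, this proves (P1).

\emph{Conclusion.} Apply Proposition \ref{prop:coll} to $\psi(g_j\cdot)$ and $\Phi(g_j\cdot)$. We find that $\kk=\C$, and that $\Phi(v)\wedge A_jv$ is tiny for most $v\in g_jU$, where $A_j^{\pm1}$ are moderate. Evaluating at $n+2$ points in general position in $g_jU\cap g_{j+1}U$ shows that $A_{j+1}$ is proportional to $A_j$ up to a tiny error. Since $J=t^{o(1)}$, a product of $J$ moderate factors is moderate. So $A_J$ is proportional to $A_0$ up to a tiny error.

The point $\gamma_0^{-1}x_t(\gamma_0\xi)$ is within $\log R$ of $x_t(\xi)$. So by \eqref{eq:slow} and \eqref{eq:psi}, $\psi(\gamma_0\xi)\rho(\gamma_0)\Phi(v)$ is tiny for most incident pairs with $v\in U$. The same holds for $\psi(\gamma_0\xi)\Phi(\gamma_0v)$. For most $v$, we can choose $n$ of these covectors with sizeable wedge, as in the proof of \eqref{eq:gp}. Hence $\Phi(\gamma_0v)\wedge\rho(\gamma_0)\Phi(v)$ is tiny for most $v\in U$. Evaluating at $n+2$ points once more gives
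\[
\rho(\gamma_0)\approx z\,A_0\gamma_0A_0^{-1}
\]
for a scalar $z$, and determinants show that $|z|\approx1$.

The eigenvalues of $\gamma_0$ are $e^{\pm l}$, with $l\ge1/R$, and numbers of modulus one. The spectrum of $\rho(\gamma_0)$ is invariant under inversion. Comparing the extreme eigenvalues gives $z^2\approx1$. Therefore $\tr\wedge^2\rho(\gamma_0)\approx\tr\wedge^2\gamma_0$, which contradicts Lemma \ref{lem:arith}(c).
\end{proof}

\section{Appendix: Hybrids with many hyperplanes}

We prove Theorem \ref{thm:examples} by finding many hyperplanes that a congruence keeps away from $\Sigma$. Jung--Reid \cite{JR} use a related mechanism to find embedded surfaces in Bianchi orbifolds.

\begin{lem}\label{lem:siegel}
Let $\mathcal L$ be an integral lattice of signature $(d,1)$, $2\le d\le n$, whose discriminant group is cyclic of order $2\Delta$. Suppose that $\Delta$ is odd with $\omega$ distinct prime factors. Then the covolume of $\mathrm O(\mathcal L)$ on $\Hy^d$ lies between $C^{-1-\omega}\Delta^{d/2}$ and $C^{1+\omega}\Delta^{d/2}$.
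\end{lem}

\begin{proof}
Siegel's formula, in the form given in \cite{GHS}, expresses the covolume as
\[
c_d\,g^{-1}(2\Delta)^{(d+2)/2}\prod_\ell\alpha_\ell^{-1}.
\]
Here $g\le C^{1+\omega}$ is the number of spinor genera and the $\alpha_\ell$ are the local densities. The formulas for $\alpha_\ell$ recalled there give $\alpha_\ell=1+O(\ell^{-2})$ for $\ell\nmid2\Delta$, and $\alpha_\ell\asymp\ell^j$ for $\ell^j\,\|\,\Delta$, $j\ge1$. Also $\alpha_2\asymp1$, since there are finitely many possibilities for $\mathcal L\otimes\Z_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}]
Let $L_0=\Z^n$ carry the form $Q_0=x_1^2+\dots+x_{n-1}^2-2x_0^2$. For a prime $m\equiv5\pmod8$, let $L=L_0\oplus\Z w$ be an orthogonal sum, with form $Q$ and $Q(w)=m$. Let $\Gamma_m$ be the level $3$ congruence subgroup of $\SO^\circ(L)$. It is torsion free, and $M_m=\Gamma_m\backslash\Hy^n$ has volume $\ll m^{n/2}$ by Lemma \ref{lem:siegel}.

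These manifolds are pairwise incommensurable, because their forms are not similar over $\mathbb Q$ \cite[2.6]{GPS}. For odd $n$, the discriminants differ. For even $n$, recall that $\pm2$ are non-squares modulo $m$. So over $\mathbb Q_m$ the form $Q$ has Witt index $\frac n2-1$, while the form attached to any other prime has Witt index $\frac n2$.

The group $\Gamma_m$ preserves $L'=L_0\oplus\Z\frac wm=L^*\cap L[1/m]$. Let $v=u+a\frac wm\in L'$, with $u\in L_0$ and $0<a<m/2$. Then $mQ(v)\equiv a^2\pmod m$. So every translate $\gamma v=u'+a'\frac wm$ has $a'\equiv\pm a\pmod m$, and hence $|a'|\ge a$. Thus
\begin{equation}\label{eq:cong}
Q_0(u')\le Q_0(u).
\end{equation}
The hypersurfaces $(\gamma v)^\perp$ and $w^\perp$ cross in $\Hy^n$ only if $Q_0(u')>0$.

Take first $u=0$ and $a=1$. By \eqref{eq:cong}, $w^\perp$ projects to an embedded hypersurface $\Sigma$. An element of $\Gamma_m$ cannot send $w$ to $-w$. So $\Sigma$ is two-sided, and its group is the level $3$ subgroup of $\SO^\circ(L_0)$. In particular, $\Sigma$ does not depend on $m$.

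Next take $a$ odd with $m/4<a<m/2$, and take $j\ge1$ with $4j+2<m/32$. Let $u$ have coordinates $x_0=j+1$, $x_1=x_2=j$, and zero otherwise. Then $u$ is primitive, $Q_0(u)=-(4j+2)$, and
\[
\Delta:=mQ(v)=a^2-m(4j+2)\asymp m^2
\]
is positive and odd. The rational hypersurface $v^\perp$ projects to a hyperplane of $M_m$, which misses $\Sigma$ by \eqref{eq:cong}. As $v$ is primitive in $L'$, the number $\Delta$ is an invariant of this hyperplane. It determines $a$, by reduction modulo $m$, and then $j$. So we have $\gg m^2$ distinct hyperplanes.

The lattice $v^\perp\cap L$ has cyclic discriminant group of order $2\Delta$. Indeed, at primes not dividing $2m$, the vector $v$ is primitive in a unimodular lattice. At $2$ and at $m$, the vector $mv$ splits off orthogonally. By Lemma \ref{lem:siegel}, each of our hyperplanes has volume $\gg m^{n-1-\eps}$.

Cut $M_m$ along $\Sigma$, and let $N_m$ be a component containing at least half of these hyperplanes. It is an arithmetic block: if $\Sigma$ does not separate, $N_m$ embeds in a double cover of $M_m$. Its boundary is one or two copies of $\Sigma$. Keep infinitely many primes for which this number is the same, and fix one of them, $m_0$. For $m\neq m_0$, glue $N_m$ to $N_{m_0}$, respecting orientations. The result is a hybrid $M$ with
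\[
\vol(M)\ll m^{n/2},\qquad\mathcal N(M)\gg m^2,\qquad\mathcal W(M)\gg m^{n+1-\eps}.
\]
Finally, $\vol(M)\to\infty$ by Theorem \ref{thm:hybrid}.
\end{proof}

\end{document}
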